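# Kátai's conjectures on sums of shifted additive functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every $k$, the additive functions for which $f_1(n+1)+\dots+f_k(n+k)$ converges, both over the reals and modulo one. This proves two conjectures of Kátai. We also prove the Erdős–Wintner theorem for $\sum_j f_j(a_jn+b_j)$, and we solve the simultaneous product representation problem for any number of linear forms.

## 1. Introduction

Erdős [Er] proved that a real additive function with $f(n+1)-f(n)\to0$ is a multiple of $\log n$. Kátai proposed the following extensions to any number of unrelated functions (see the surveys [K3, K4]).

**Conjecture A.** Let $f_1,\dots,f_k$ be completely additive, with values in $\mathbb T=\mathbb R/\mathbb Z$ or another compact abelian group. If $\sum_j f_j(n+j)\to0$, then each $f_j$ extends to a continuous homomorphism on $\mathbb R_{>0}$. If the sum vanishes identically, then every $f_j$ is zero.

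**Conjecture B.** Let $f_1,\dots,f_k$ be real and additive. If $\sum_j f_j(n+j)\to0$, then $f_j=\lambda_j\log+u_j$, where $u_j$ vanishes on the powers of all but finitely many primes.

### Previous results

*Modulo one.* The case $f(n+1)-f(n)\to0$ is due to Wirsing and to Tang and Shao [WTS]. Klurman [Kl] proved its averaged form, and Klurman and Mangerel [KM] studied the limit points of these differences. The case of an identically vanishing sum was known for small $k$; see [K2, K3].

*Over the reals.* Elliott treated two summands [E3], and linear combinations of shifts of a single function [E2]. Kátai [K1] gave sufficient conditions for a sum of shifted additive functions to have a limiting distribution. Necessity was proved by Hildebrand [H] for $f(n+1)-f(n)$ and by Elliott [E4] for two general summands; see also Timofeev [Ti].

*Product representations.* The systematic theory begins with [E3]. Elliott and Kish [EK] settled the case of two linear forms, using Tao's two-point theorem [Ta].

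*Higher correlations.* The natural tool for $k\ge3$ is Elliott's conjecture on $k$-point correlations, which is open. The recent preprint [O] concerns $k=2$. Teräväinen [Te2] proved a "99%" version for all $k$, for functions whose values are roots of unity of fixed order.

To my knowledge, none of the three theorems below was known for general $k$.

### Results

**Theorem 1.** *Let $h_1,\dots,h_k$ be distinct integers and let $f_1,\dots,f_k:\mathbb N\to\mathbb T$ be additive. If $\sum_j f_j(n+h_j)\to c$, then*
$$f_j(n)=t_j\log n+v_j(n),$$
*where the $t_j$ are real numbers with sum $0$, the $v_j$ are periodic additive functions, and $\sum_jv_j(n+h_j)=c$ identically. If $f_j$ is completely additive, then $v_j=0$. Conjecture A holds.*

For the other results, fix forms $L_j(n)=a_jn+b_j$, $1\le j\le k$, with positive integer coefficients and $a_ib_j\ne a_jb_i$ for $i\neq j$. Put
$$R=k!\,\prod_j a_j\prod_{i<j}|a_ib_j-a_jb_i|.$$
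For real $u$, let $u^*=u$ if $|u|\le1$ and $u^*=0$ otherwise.

**Theorem 2.** *Let $f_1,\dots,f_k$ be real additive functions, and put $\Lambda(n)=\sum_jf_j(L_j(n))$.*

*(a) The distribution of $\Lambda(n)-\alpha(x)$ on $n\le x$ converges for some centering $\alpha(x)$ if and only if one can write $f_j=\lambda_j\log+u_j$ with*
$$\sum_p\frac{\min(1,u_j(p)^2)}p<\infty\qquad(1\le j\le k).\tag{1}$$

*(b) $\Lambda$ has a limiting distribution if and only if (1) holds, $\sum_j\lambda_j=0$, and $\sum_p p^{-1}\sum_ju_j(p)^*$ converges.*

*(c) Suppose $\Lambda(n)$ converges along a set of density one. Then $f_j=\lambda_j\log+u_j$, where $\sum_j\lambda_j=0$, each $u_j$ vanishes on the powers of every prime $p\nmid R$, and $\sum_ju_j(L_j(n))$ is constant. In particular, Conjecture B holds.*

**Theorem 3.** *Let $\Gamma\le(\mathbb Q_{>0})^k$ be generated by the tuples $(L_1(n),\dots,L_k(n))$ with $n\ge n_0$. Then $\Gamma$ does not depend on $n_0\geq1$. There is an $e\geq1$ such that $\Gamma$ contains every tuple of positive integers $(r_j)$ with $r_j\equiv1\pmod{a_j^e}$. In particular, $(\mathbb Q_{>0})^k/\Gamma$ is finitely generated.*

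### Method

We adapt the scheme that Klurman and Mangerel [KM] used for $f(n)\overline{f(n+1)}$. It has three steps:

1. Use a two-point correlation theorem to show that a power of $f$ is pretentious.
2. Separate a factor of finite order from a pretentious factor.
3. Dilate by a highly divisible integer to freeze the small primes, and read off exact information.

For $k\ge3$, the first step appears to need $k$-point correlations. We show that two-point correlations suffice near the trivial solution (Proposition 4.1). Compactness then shows that a power of every exact solution is pretentious, and the scheme goes through.

For Theorem 1 we use many dilations at once, arranged in a cube so that the unknown values cancel. That proof is elementary. The cancellation is the familiar one behind Gowers norms, and a similar alternating sum appears in [TT]. Fixing a prime sum at a small value and then linearizing, as in §4, also occurs in the recent work on Erdős's monotonicity problem described in [M].

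We do not treat convergence modulo one for general leading coefficients $a_j$, or along a set of density one.

Throughout, $p$ and $\ell$ are primes, $\nu_p$ is the $p$-adic valuation, and $[k]=\{1,\dots,k\}$.

## 2. Proof of Theorem 1

We may assume $1\le h_1<\dots<h_k$. In this section $\Lambda(n)=\sum_jf_j(n+h_j)$.

### 2.1. A cube of dilations

Given positive integers $w_i$, write $w_S=\sum_{i\in S}w_i$. For $S\subseteq[k]$, write $H_S=\sum_{i\in S}w_ih_i$. For integers $m$ and $d\geq 0$, put
$$y_{j,S}=m-H_S+(d+w_S)h_j=m+dh_j+\sum_{i\in S}w_i(h_j-h_i).\tag{2}$$
This does not change when $j$ is added to or removed from $S$. Moreover, if $d+w_S>0$, then
$$y_{j,S}=(d+w_S)(n_S+h_j),\qquad n_S=\frac{m-H_S}{d+w_S}.\tag{3}$$
The next lemma lets us make all the $n_S$ integers.

**Lemma 2.1.** *Let $W$ be divisible by every prime up to $4^{r+1}$. Let $A_1,\dots,A_r$ be positive integers whose prime factors divide $W$, with $WA_i\mid A_{i+1}$. There are positive multiples $w_i$ of $A_i$ such that*
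$$w_S=A_{\min S}B_S\qquad(\emptyset\ne S\subseteq[r]),$$
*where the integers $B_S$ are pairwise coprime and coprime to $W$.*

*Proof.* Take $w_i=A_i(1+Wx_i)$, with the $x_i$ independent and uniform in $\{1,\dots,X\}$. Then $B_S\equiv1\pmod W$.

Fix $p\nmid W$ and distinct nonempty $S,T$. By symmetry, assume there is an $i\in S\setminus T$, and pick $j\in T$. With the other variables fixed, the condition $p\mid w_T$ determines $x_j$ modulo $p$, and then $p\mid w_S$ determines $x_i$ modulo $p$. So both hold with probability at most $2/p^2+2/X^2$.

Only primes $p=O(X)$ can occur. The total failure probability is therefore at most $4^r(2\cdot4^{-r-1}+O(1/X))$, which is less than $1$ for large $X$. ∎

### 2.2. One function on one progression

Write $\Delta F(n)=F(n+1)-F(n)$. Call a $\mathbb T$-valued sequence $F$, defined for large $n$, *tame* if $\Delta^sF(n)\to0$ for some $s\ge1$.

Tame sequences form a group containing the constants and the sequences $t\log n$. If $\Delta F$ is tame, so is $F$. If $F$ is tame, so is $F(an+b)$ for integers $a\ge1$ and $b$, because $z-1$ divides $z^a-1$.

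**Lemma 2.2.** *Let $u:\mathbb N\to\mathbb T$ be completely additive. Suppose $u(Nn+r)$ is tame, where $N,r\ge1$. Then there are $t\in\mathbb R$ and $a\ge1$ such that $u(d)=t\log d$ for all $d\equiv1\pmod{N^a}$.*

*Proof.* Let $\mathcal A=\{r,r+N,\dots\}$ and $\mathcal D=\{1,1+N,\dots\}$, so that $d\mathcal A\subseteq\mathcal A$ for $d\in\mathcal D$. For a function $F$ on $\mathcal A$, write $\nabla F(m)=F(m+N)-F(m)$. Then
$$\nabla^i[F(d\,\cdot)](m)=\sum_{0\le j_1,\dots,j_i<d}(\nabla^iF)\big(dm+N(j_1+\dots+j_i)\big).\tag{4}$$

*Lifting to the reals.* Suppose $\nabla^su\to0$ on $\mathcal A$. Choose real lifts $U(m)$ of $u(m)$ successively, so that $|\nabla^sU|\le1/2$. Then $\nabla^sU\to0$.

For $d\in\mathcal D$, the function $U(dm)-U(m)$ equals $u(d)$ modulo one. Its $s$th difference is therefore an integer, and it tends to zero by (4). Hence
$$U(dm)-U(m)=P_d(m)$$
for all large $m\in\mathcal A$, where $P_d$ is a real polynomial of degree less than $s$.

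Computing $P_{dd'}$ in two ways gives
$$P_d(d'x)+P_{d'}(x)=P_{d'}(dx)+P_d(x).$$
So for $i\ge1$ the coefficient of $x^i$ in $P_d$ is $\gamma_i(d^i-1)$, with $\gamma_i$ independent of $d$. Put $Q(x)=\sum_{1\le i<s}\gamma_ix^i$, $V=U-Q$ and $c(d)=P_d(0)$. Then $\nabla^sV\to0$ and
$$V(dm)=V(m)+c(d)\qquad(d\in\mathcal D,\ m\in\mathcal A,\ m\ge m_0(d)).\tag{5}$$

*Lowering the order.* Fix $d\in\mathcal D$ with $d>1$. For large $m\in\mathcal A$, let $m'$ be the largest element of $\mathcal A$ with $dm'\le m$. Thus $m-dm'<dN$.

Suppose $i\ge1$ and $\nabla^{i+1}V\to0$. By (4) and (5),
$$\nabla^iV(m')=d^i\,\nabla^iV(m)+o(1).$$
Thus $|\nabla^iV(m)|\le\frac12|\nabla^iV(m')|+o(1)$. This shows first that $\nabla^iV$ is bounded, and then that it tends to zero. By descending induction, $\nabla V\to0$.

Now (5) gives $V(m)=V(m')+c(d)+o(1)$, while $\log m=\log m'+\log d+o(1)$. Iterating, we get $V(m)/\log m\to c(d)/\log d$. The left side does not involve $d$, so $c(d)=t\log d$ for a single $t$.

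*Removing the polynomial.* The polynomial $P_{N+1}$ is constant modulo one on a tail of $\mathcal A$. Its nonconstant coefficients are therefore rational, so $Q\in\mathbb Q[x]$. Every $P_d$ is then periodic modulo one, and the congruence $u(d)\equiv P_d(m)$ extends to $m=r$. Hence
$$v(d):=u(d)-t\log d=Q(dr)-Q(r)\quad\text{in }\mathbb T\qquad(d\in\mathcal D).$$
The right side has a period $N^aM$ with $a\geq1$ and $(M,N)=1$. Choose $d'\equiv1\pmod{N^a}$ divisible by $M$. If $d\equiv1\pmod{N^a}$, then $dd'\equiv d'\pmod{N^aM}$. So $v(d)=v(dd')-v(d')=0$. ∎

### 2.3. Completely additive functions

**Proposition 2.3.** *If the $f_j:\mathbb N\to\mathbb T$ are completely additive and $\Lambda$ is tame, then each $f_j$ equals $t_j\log$ for some real $t_j$.*

*Proof.* We first prove this for the sum $u=f_1+\dots+f_k$.

Take any $W$ divisible by all primes up to $4^{k+1}$. Apply Lemma 2.1 to $A_i=W^i$, $1\leq i\le k$. Put $N=\prod_SB_S$, and choose $r\geq 1$ with $W^kr\equiv H_S\pmod{B_S}$ for all nonempty $S$.

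Use (2) and (3) with $d=0$ and $m=W^k(Nn+r)$. Since $W^{\min S}$ divides both $m$ and $H_S$, each $n_S$ with $S\neq\emptyset$ is a linear function of $n$ with integer coefficients and positive slope.

For each $j$ we have $\sum_S(-1)^{|S|}f_j(y_{j,S})=0$, by pairing $S$ with $S\cup\{j\}$. Summing over $j$ gives, for large $n$,
$$u(m)+\sum_{S\ne\emptyset}(-1)^{|S|}\big(u(w_S)+\Lambda(n_S)\big)=0.$$
Thus $u(Nn+r)$ is tame. By Lemma 2.2, $u=t\log$ on the class $1$ modulo $N_1$, where $N_1$ is a power of $N$.

Repeat the argument with $W$ divisible by $N_1$. This gives $u=t'\log$ on the class $1$ modulo some $N_2$ coprime to $N_1$. Then $(t-t')\log d$ is an integer throughout an infinite progression. Its consecutive differences tend to zero, so $t=t'$.

Any prime $\ell$ is coprime to one of the two moduli, say $N_1$. Choose $d$ with $\ell d\equiv1\pmod{N_1}$ and $d\equiv1\pmod{N_2}$. Then $u(\ell)=u(\ell d)-u(d)=t\log\ell$. Hence $u=t\log$.

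To finish, insert zero functions so that $h_j=j$, and induct on $k$. The case $k=1$ has just been proved. For $k>1$, put
$$F_i=f_{i+1}+\dots+f_k,\qquad\Lambda'(n)=\sum_{i=1}^{k-1}F_i(n+i).$$
Then $\Delta\Lambda'(n)=\Lambda(n)-u(n+1)$ is tame, so $\Lambda'$ is tame. By induction each $F_i$ is a multiple of $\log$. Since $u$ is one too, so is each $f_j$. ∎

### 2.4. General additive functions

**Lemma 2.4.** *If the $f_j$ are additive and $\Lambda(n)$ converges, then each $f_j$ is the sum of a completely additive function and a periodic additive function.*

*Proof.* Fix a prime $\ell$, and let $b$ be least with $\ell^b>h_k$. Take $W$ divisible by $\ell^b$ and by all primes up to $4^{k+2}$. For an arbitrary integer $E\ge0$, apply Lemma 2.1 to
$$A_i=W^i\quad(i\le k),\qquad A_{k+1}=\ell^EW^{k+1}.$$
Use (2) and (3) with $d=w_{k+1}$ and $m=dn$. Then $n_\emptyset=n$. For $\emptyset\ne S\subseteq[k]$ we have $d+w_S=W^{\min S}B_{S\cup\{k+1\}}$, and the last factor is coprime to $d$. So all the $n_S$ are integers when $n$ lies in a suitable residue class $\mathcal C$, whose modulus is coprime to $W$.

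On $\mathcal C$, the sum $\Phi(n)=\sum_{S\subseteq[k]}(-1)^{|S|}\Lambda(n_S)$ tends to zero. Pairing $S$ with $S\cup\{j\}$ gives
$$\Phi(n)=\sum_j\sum_{S\not\ni j}(-1)^{|S|}\left[f_j\Big(\frac{y_{j,S}}{d+w_S}\Big)-f_j\Big(\frac{y_{j,S}}{d+w_S+w_j}\Big)\right].$$
Write $\Phi=\sum_p\Phi_p$, where $\Phi_p$ is obtained by replacing each $f_j(z)$ by $f_j(p^{\nu_p(z)})$. Only the primes dividing some $d+w_S$ contribute, and each $\Phi_p$ is locally constant in the $p$-adic topology.

Given large $n,n'\in\mathcal C$, the Chinese remainder theorem supplies arbitrarily large $n''\in\mathcal C$ with
$$\Phi(n'')=\Phi_\ell(n')+\sum_{p\ne\ell}\Phi_p(n).$$
The right side must therefore vanish. So $\Phi_\ell(n')$ is independent of $n'$.

If $S\ne\emptyset$ and $j\notin S$, the term $w_i(h_j-h_i)$ with $i=\min S$ has strictly the smallest $\ell$-adic valuation in the last expression in (2). So these $S$ contribute a constant to $\Phi_\ell$. The terms with $S=\emptyset$ now show that
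$$\sum_j\big[f_j(\ell^{\alpha_j+E_j})-f_j(\ell^{\alpha_j})\big]$$
is constant for large $n\in\mathcal C$, where $\alpha_j=\nu_\ell(n+h_j)$ and $E_j=E+(k+1-j)\nu_\ell(W)$.

Fix $j$. We can give $\alpha_j$ any value $\alpha\ge b$, and then $\alpha_i=\nu_\ell(h_i-h_j)$ for all $i\ne j$. Hence $f_j(\ell^{\alpha+E_j})-f_j(\ell^\alpha)$ is independent of $\alpha\ge b$. If $\ell>h_k$, then $b=1$, and taking $\ell\mid n$ shows that $\alpha=0$ may be included.

Put $\phi(\alpha)=f_j(\ell^{\alpha+1})-f_j(\ell^\alpha)$. We have shown that $\phi(\alpha+E_j)=\phi(\alpha)$ in this range of $\alpha$. Since $E$ is arbitrary, $\phi$ is constant for $\alpha\ge b$, and for all $\alpha\ge0$ when $\ell>h_k$.

Call this constant $\tilde f_j(\ell)$, and extend $\tilde f_j$ completely additively. Then $f_j-\tilde f_j$ is periodic. ∎

### 2.5. Conclusion

Write $f_j=\tilde f_j+v_j$ as in Lemma 2.4, and let $q$ be a common period of the $v_j$. Put $F_{h_j}=\tilde f_j$, and $F_h=0$ for all other integers $h$. Then
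$$\sum_h(F_{h-q}-F_h)(n+h)=\Lambda(n+q)-\Lambda(n)\to0.$$
By Proposition 2.3, each $F_{h-q}-F_h$ is a multiple of $\log$. Induction on $h$ gives $\tilde f_j=t_j\log$.

Along a residue class modulo $q$, the sequence $(\sum_jt_j)\log n$ now converges modulo one. So $\sum_jt_j=0$. The periodic sequence $\sum_jv_j(n+h_j)$ then tends to $c$, and hence equals $c$. If $f_j$ is completely additive, then $v_j(d)=v_j(dq)-v_j(q)=0$.

Next, let the $f_j$ be completely additive with values in a compact abelian group $G$, and let their shifted sum tend to zero. Each character $\chi:G\to\mathbb T$ satisfies $\chi\circ f_j=t_j(\chi)\log$. The number $t_j(\chi)$ is unique, hence additive in $\chi$. By Pontryagin duality, the rule $\chi(\psi_j(x))=t_j(\chi)\log x$ defines a continuous homomorphism $\psi_j:\mathbb R_{>0}\to G$ extending $f_j$.

The last assertion of Conjecture A follows from this fact, which we use again in §6:

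$(\ast)$ *If $\sum_jt_j=0$ and $\sum_jt_j\log L_j(n)$ is constant modulo one for large $n$, then all $t_j=0$.*

Indeed, the sum is analytic at infinity and equals its limit at all large integers. So it is constant. Its derivative $\sum_jt_j/(z+b_j/a_j)$ vanishes, and the points $-b_j/a_j$ are distinct. ∎

## 3. Two-point estimates

From now on, implied constants may depend on the forms $L_j$. Write $\mathbb E_x$ for the average over $1\le n\le x$.

In this section $X\to\infty$ along a sequence, and all functions may depend on $X$. Let $I=[X/\log X,X]$. Let $\mathbb E^{\log}$ be the average over $n\in I$ with weights proportional to $1/n$, and put
$$\mathbf E=\frac1{\log\log X}\int_I\mathbb E_x\,\frac{dx}x.$$
Interchanging sum and integral gives $\mathbf EF=\mathbb E^{\log}F+o(1)$ for bounded $F$.

### 3.1. Quoted results

**(T1)** [Te1, Theorem 1.4]. Let $G:\mathbb N\to[-1,1]$ be multiplicative. Suppose its mean on each fixed residue class in $[X,2X]$ is $\mu+o(1)$, where $\mu=\mu_X$. Then $\mathbb E^{\log}G(n)G(n+h)=\mu^2+o(1)$ for each fixed $h\ne0$.

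**(T2)** Tao's entropy decrement argument [Ta], in the form [Te2, Lemma 5.1]. Let $G,G'$ be multiplicative and bounded by $1$. Fix $D\geq2$, and let $\omega_p$, for $p\le D$, be the probability weights proportional to $1/p$. For large $X$,
$$\mathbb E^{\log}G(L_i(n))G'(L_j(n))=\sum_{p\le D}\omega_p\overline{G(p)G'(p)}\;\mathbb E^{\log}G(a_in+pb_i)G'(a_jn+pb_j)+O(\eta(D)),$$
where $\eta(D)\to0$ as $D\to\infty$, uniformly in $G,G'$.

**(T3)** [Te2, Theorem 2.6]. Let $g_1,\dots,g_k$ be fixed multiplicative functions with values in the $M$th roots of unity. If $\limsup_x|\mathbb E_x\prod_jg_j(L_j(n))|=1$, then for each $j$ there is a Dirichlet character $\chi_j$ with
$$\sum_p\frac{1-\operatorname{Re}g_j(p)\overline{\chi_j(p)}}p<\infty.$$

**(M)** For a real function $\theta$ on the primes with $|\theta|\le\pi$, let $Z(n)=\sum_{p\le x}\theta(p)(1_{p\mid n}-1/p)$ and $\sigma=\sum_{p\le x}\theta(p)^2/p$. Uniformly in $\theta$, as $x\to\infty$,
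$$\mathbb E_xZ^2\ll\sigma+o(1),\qquad \mathbb E_xZ^4\ll\sigma^2+\|\theta\|_\infty^2\sigma+o(1),$$
$$\mathbb E_xZ^2+o(1)\gg\min_{\lambda\in\mathbb R}\Big(\lambda^2+\sum_{p\le x}\frac{(\theta(p)-\lambda\log p)^2}p\Big).$$
These are the Turán–Kubilius inequality, Elliott's higher-moment version [E1], and Ruzsa's lower bound [R]. The $o(1)$ terms absorb differences of centering.

### 3.2. Orthogonality

Call a real function $\theta=\theta_X$ on the primes *admissible* if:

- it is supported on the primes $p\le X$ with $p\nmid R$;
- $|\theta|\le\pi$ and $\sigma(\theta):=\sum_p\theta(p)^2/p=O(1)$;
- $\theta(p)\to0$ for each fixed $p$.

Put $Z_\theta(m)=\sum_p\theta(p)(1_{p\mid m}-1/p)$.

**Lemma 3.1.** *Let $\theta,\theta'$ be admissible. Then the following hold, with (a) and (b) uniform in $x\in I$.*

*(a) $\mathbb E_xZ_\theta(L_j(n))=o(1)$ and $\mathbb E_xZ_\theta(L_j(n))^2=\mathbb E_xZ_\theta(n)^2+o(1)$.*

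*(b) The two upper bounds in (M) hold for $Z_\theta(L_j(n))$, with $\sigma=\sigma(\theta)$.*

*(c) $\mathbf E\,Z_\theta(L_i(n))Z_{\theta'}(L_j(n))=o(1)$ for $i\ne j$.*

*Proof.* Let $C=\max_j(a_j+b_j)$. The primes between $X/\log X$ and $CX$ have reciprocal sum $o(1)$.

(a) For $(d,R)=1$, the frequencies of $d\mid L_j(n)$ and of $d\mid n$ are both $1/d+O(1/x)$. Both vanish if $d>Cx$. Up to $Cx$ there are $O(x/\log x)$ primes and $O(x\log\log x/\log x)$ products of two primes. Also $\sum_p|\theta(p)|/p\ll\log\log X$. Expanding the two moments gives (a).

(b) Extend the sum to all $m\le Cx$ and apply (M).

(c) Fix a small $\kappa>0$. Call a prime *small* if $p\le X^\kappa$, *medium* if $X^\kappa<p\le X^{1-2\kappa}$, and *large* otherwise. Split $\theta$ and $\theta'$ accordingly.

By (b) and Cauchy–Schwarz, the terms involving large primes contribute $O(\sqrt\kappa)+o(1)$. For primes $p,p'\nmid R$,
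$$\mathbb E_x\Big(1_{p\mid L_i(n)}-\frac1p\Big)\Big(1_{p'\mid L_j(n)}-\frac1{p'}\Big)=-\frac{1_{p=p'}}{p^2}+O(1/x).$$
So the pairs with one small prime and no large prime contribute
$$O\Big(\frac{X^{1-\kappa}}x+\sum_p\frac{|\theta(p)\theta'(p)|}{p^2}\Big)=o(1).$$
It remains to prove (c) for $\theta,\theta'$ supported on the medium primes, with $\kappa$ fixed. By bilinearity, we may assume $\theta,\theta'\ge0$.

*Passing to multiplicative functions.* Put $U(m)=\sum_{p\mid m}\theta(p)$, which is $O_\kappa(1)$ for $m\le X^2$. For fixed $0<s<1$, the function $G=e^{-sU}$ is multiplicative with values in $[0,1]$, and
$$U=(1-G)/s+O_\kappa(s).$$
Define $G'$ in the same way from $\theta'$. It suffices to show that $G(L_i(n))$ and $G'(L_j(n))$ have covariance $o(1)$ under $\mathbb E^{\log}$. Indeed, we can then use (a) and let $s\to0$.

Write $G=1*\rho$. Then $|\rho|\le1$, and $\rho$ is supported on integers with no prime factor up to $X^\kappa$. By the upper bound sieve, there are $O_\kappa(y/\log X)$ such integers up to any $y\ge\sqrt X$. Put $\mu=\sum_{d\le X}\rho(d)/d$. For fixed $a,q$ and $X/\log^2X\le y\le X\log X$, it follows that
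$$\sum_{\substack{m\le y\\ m\equiv a\ (q)}}G(m)=\frac yq\sum_{d\le y}\frac{\rho(d)}d+O_\kappa\Big(\frac y{\log X}\Big)=(\mu+o(1))\frac yq.\tag{6}$$
The same holds for $G'$, with a mean $\mu'$. By (6) and (T1), the function $F=G'-\mu'$ satisfies
$$\mathbb E^{\log}F(m)F(m+h)=o(1)\qquad(h\ne0\text{ fixed}).\tag{7}$$

*General linear forms.* For large $X$, both $G$ and $G'$ are unchanged when the argument is multiplied by a fixed integer. By (T2) and (6), the covariance is
$$\sum_{p\le D}\omega_p\,\mathbb E^{\log}G(a_in+pb_i)F(a_jn+pb_j)+O(\eta(D))+o(1).$$
Substitute $m=a_j(a_in+pb_i)$, and put $h=a_ib_j-a_jb_i\neq0$. The summand becomes $G(m)F(m+ph)$, restricted to $m\equiv pa_jb_i\pmod{a_ia_j}$. Splitting the primes into residue classes bounds the sum over $p$ by
$$\ll\sum_{r\bmod a_ia_j}\mathbb E^{\log}\Big|\sum_{\substack{p\le D\\ p\equiv r\ (a_ia_j)}}\omega_pF(m+ph)\Big|+o(1)\ll\Big(\sum_{p\le D}\omega_p^2\Big)^{1/2}+o(1).$$
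The last step uses Cauchy–Schwarz and (7). Since $\sum_{p\leq D}\omega_p^2\to0$ as $D\to\infty$, the covariance is $o(1)$. Letting $\kappa\to0$ proves (c). ∎

## 4. Rigidity near the trivial solution

Take $\arg z\in(-\pi,\pi]$. The function $|\arg z|$ is continuous on the unit circle. We use the standard fact that
$$\sum_p\frac{\arg(p^{i\tau})^2}p=\infty\qquad(\tau\ne0).\tag{8}$$

**Proposition 4.1.** *There is a $\delta>0$, depending only on the forms, with the following property. Let $g_1,\dots,g_k$ be multiplicative functions of modulus one such that*

*(i) $|g_j(n)-1|\le\delta$ for all $j$ and all $n\le1/\delta$;*

*(ii) $\big|\mathbb E_x\prod_jg_j(L_j(n))\big|\ge1-\delta$ for all $x\ge1$.*

*Then there are $\tau_j\in[-1,1]$ with $\sum_p\arg(g_j(p)p^{-i\tau_j})^2/p\le1$.*

*Proof.* Define
$$\beta_j(X)=\min_{|\tau|\le1}\sum_{p\le X}\frac{\arg(g_j(p)p^{-i\tau})^2}p,\qquad\beta=\sum_j\beta_j.$$
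Fix a small $\varepsilon>0$. The implied constants below do not depend on $\varepsilon$. If $\beta(X)<\varepsilon$ for all $X$, the conclusion follows from the compactness of $[-1,1]$.

Suppose the proposition is false. Take counterexamples along a sequence $\delta\to0$, and in each let $X$ be least with $\beta(X)\ge\varepsilon$. By (i), $X\to\infty$. The jump of $\beta$ at a prime $p$ is at most $k\pi^2/p$, so $\beta(X)=\varepsilon+o(1)$.

Let $\tau_j$ attain the minimum in $\beta_j(X)$. By (i), any limit point $\tau$ of $\tau_j$ satisfies $\sum_p\arg(p^{-i\tau})^2/p\le\varepsilon$. So $\tau_j\to0$, by (8).

Put $\theta_j(p)=\arg(g_j(p)p^{-i\tau_j})$ for $p\le X$ with $p\nmid R$, and $\theta_j(p)=0$ otherwise. These functions are admissible, and $\sigma(\theta_j)=\beta_j(X)+o(1)$. Set
$$Z(n)=\sum_jZ_{\theta_j}(L_j(n)).$$
We prove incompatible bounds for $\mathbf EZ^2$.

*Lower bound.* Apply Lemma 3.1(a) and Ruzsa's inequality to $\theta_j$, for $x\in I$. If $|\lambda|>1/2$, then $\lambda^2>\beta_j(X)$. If $|\lambda|\le1/2$, then $\tau_j+\lambda\in[-1,1]$ for large $X$, and the definition of $\beta_j$ gives
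$$\sum_{p\le x}\frac{(\theta_j(p)-\lambda\log p)^2}p\ge\sum_{p\le X}\frac{\arg(g_j(p)p^{-i(\tau_j+\lambda)})^2}p-o(1)\ge\beta_j(X)-o(1).$$
So $\mathbb E_xZ_{\theta_j}(L_j(n))^2+o(1)\gg\beta_j(X)$. By Lemma 3.1(c), the cross terms are negligible. Thus, for large $X$,
$$\mathbf EZ^2\gg\varepsilon.\tag{9}$$

*Using hypothesis (ii).* We have
$$\Big|g_j(m)m^{-i\tau_j}-\exp\Big(i\sum_{p\mid m}\theta_j(p)\Big)\Big|\le\sum_{p^a\|m}\big|g_j(p^a)p^{-ia\tau_j}-e^{i\theta_j(p)}\big|.$$
The right side has mean $o(1)$ over $m\le Cx$, uniformly in $x\in I$. To see this, note that nonzero terms have $a\ge2$, or $p\mid R$, or $X<p\le CX$. Dominated convergence handles the first two kinds, and the primes of the third kind have reciprocal sum $o(1)$.

Also $\mathbb E_x|L_j(n)^{i\tau_j}-x^{i\tau_j}|\ll|\tau_j|=o(1)$. Thus (ii) gives $|\mathbb E_xe^{iZ}|=1-o(1)$. With $c_x=\arg\mathbb E_xe^{iZ}$, this says
$$\mathbb E_x|e^{iZ}-e^{ic_x}|^2=o(1)\qquad\text{uniformly in }x\in I.\tag{10}$$
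By Lemma 3.1(b), $\mathbb E_x|Z|\ll\sqrt\varepsilon$ for large $X$. Hence $|c_x|\le1/2$.

*Upper bound.* Let $\mathcal B_j=\{p:|\theta_j(p)|>\varepsilon^{1/6}\}$. For large $X$,
$$\sum_j\sum_{p\in\mathcal B_j}\frac1p\le2\varepsilon^{2/3}.$$
Let $Z^\flat$ be $Z$ with the primes of $\mathcal B_j$ deleted from $\theta_j$, for each $j$. Let $\Omega(n)$ count the pairs $(j,p)$ with $p\in\mathcal B_j$ and $p\mid L_j(n)$. Then $|Z-Z^\flat|\le\pi\Omega+1/2$, and
$$\mathbf E(Z^\flat)^4\ll\varepsilon^{4/3}+o(1),\qquad\mathbf E\,\Omega(\Omega-1)\ll\varepsilon^{4/3}+o(1).\tag{11}$$
The first bound follows from Lemma 3.1(b). For the second, two distinct primes $p,p'$ divide the same $L_j(n)$ with frequency $O(1/pp')$. For two different forms, apply Lemma 3.1(a) and (c) to the admissible functions $1_{\mathcal B_j}$.

If $|Z^\flat|\le1$ and $\Omega\le1$, then $|Z-c_x|\le\pi+2<2\pi$. In that case $(Z-c_x)^2\ll|e^{iZ}-e^{ic_x}|^2$. In every other case, $(Z-c_x)^2\ll(Z^\flat)^4+\Omega(\Omega-1)$. So always
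$$(Z-c_x)^2\ll|e^{iZ}-e^{ic_x}|^2+(Z^\flat)^4+\Omega(\Omega-1).$$
Finally, $\mathbb E_xZ^2\le\mathbb E_x(Z-c_x)^2+(\mathbb E_xZ)^2$. By (10), (11) and Lemma 3.1(a),
$$\mathbf EZ^2\ll\varepsilon^{4/3}+o(1).$$
This contradicts (9) when $\varepsilon$ is small enough. ∎

## 5. Proof of Theorem 2

We first record the classical computation in which the small primes are frozen (compare [K1, Kl]). Suppose $f_j=\lambda_j\log+u_j$ and (1) holds. Put
$$\lambda=\sum_j\lambda_j,\qquad m_p=\frac1p\sum_ju_j(p)^*,\qquad A(x)=\sum_{p\le x}m_p.$$
For $z\in\mathbb Z_p$ that is not a root of any $L_j$, put
$$Y_p(z)=\sum_ju_j\big(p^{\nu_p(L_j(z))}\big).$$
Regard the $Y_p$ as independent random variables under Haar measure. Let $\xi$ be uniform on $(0,1)$ and independent of them.

**Lemma 5.1.** *(a) The distribution of $\Lambda(n)-\lambda\log x-A(x)$ on $n\le x$ converges to that of*
$$\sum_j\lambda_j\log a_j+\lambda\log\xi+\sum_p(Y_p-m_p).$$

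*(b) Suppose $|\mathbb E_xe^{it\Lambda}|\to1$ for some $t\ne0$. Then $\lambda=0$, and $e^{itu_j(p^a)}=1$ for all $j$, $a$ and $p\nmid R$. Moreover, $\exp(it\sum_ju_j(L_j(n)))$ is independent of $n$.*

*Proof.* (a) For $p\nmid R$, let $Y_p'=\sum_ju_j(p)^*1_{p\mid L_j(z)}$, which has mean $m_p$. By (1), both $\sum_p\mathbb P(Y_p\ne Y'_p)$ and $\sum_p\operatorname{Var}Y_p'$ are finite. So $\sum_p(Y_p-m_p)$ converges almost surely.

For fixed $y$, equidistribution in residue classes shows that $(n/x,(Y_p(n))_{p\le y})$ converges in law to $(\xi,(Y_p)_{p\le y})$.

Discard those $n\le x$ for which some $L_j(n)$ is divisible by the square of a prime $p>y$, or by a prime $p>y$ with $|u_j(p)|>1$. By (1), their proportion tends to zero as $y\to\infty$, uniformly in $x$. For the remaining $n$, the primes above $y$ contribute
$$\sum_j\sum_{p>y,\ p\mid L_j(n)}u_j(p)^*$$
to $\sum_j u_j(L_j(n))$. By the Turán–Kubilius inequality, the mean square of the difference between this and $A(x)-A(y)$ is
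$$\ll\sum_j\sum_{p>y}\frac{(u_j(p)^*)^2}p+o(1).$$
Let $x\to\infty$ and then $y\to\infty$.

(b) The characteristic function of the limit law has modulus one at $t$. By independence, $\xi^{it\lambda}$ and every $e^{itY_p}$ are almost surely constant. So $\lambda=0$. Since $Y_p$ is locally constant, $e^{itY_p}$ is constant on its whole domain.

For $p\nmid R$, the forms have $k<p$ distinct roots modulo $p$. So $Y_p$ takes the value $0$ and each value $u_j(p^a)$. The remaining assertions follow. ∎

*Proof of Theorem 2.* (a) Sufficiency is Lemma 5.1(a).

For necessity, the centered distributions are tight. So there is a $t_0>0$ such that $g_j=e^{itf_j}$ satisfies both hypotheses of Proposition 4.1 whenever $|t|\le t_0$. Let $\tau_j(t)\in[-1,1]$ be the resulting exponents.

By the triangle inequality and (8), we have $\tau_j(s+t)=\tau_j(s)+\tau_j(t)$ whenever all three are defined. A bounded additive function on $[-t_0,t_0]$ is linear, so $\tau_j(t)=\lambda_jt$. With $u_j=f_j-\lambda_j\log$, we obtain
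$$\sum_p\frac{1-\cos(tu_j(p))}p\le1\qquad(|t|\le t_0).$$
Integrate over $[0,t_0]$ and use $\int_0^{t_0}(1-\cos tu)\,dt\gg_{t_0}\min(1,u^2)$. This gives (1).

(b) By part (a) and Lemma 5.1(a), $\Lambda$ has a limiting distribution exactly when (1) holds and $\lambda\log x+A(x)$ converges. Since $A(x)\ll\log\log x$, the latter means that $\lambda=0$ and $A(x)$ converges.

(c) Here $\Lambda$ has a degenerate limiting distribution. So (1) holds, and Lemma 5.1(b) applies for every $t\ne0$. This gives all the assertions. ∎

## 6. Proof of Theorem 3

Call a tuple $g=(g_1,\dots,g_k)$ of completely multiplicative functions of modulus one a *solution* if $\prod_jg_j(L_j(n))$ is constant for $n\ge1$. The solutions form a compact group $\mathcal G$ in the topology of pointwise convergence. Let $\mathcal G_0$ be the subgroup of solutions for which there are real $\tau_j$ with
$$\sum_p\frac{\arg(g_j(p)p^{-i\tau_j})^2}p<\infty\qquad(1\le j\le k).$$

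**Step 1: a power of every solution is pretentious.** By Proposition 4.1, $\mathcal G_0$ contains a neighbourhood of the identity. It is therefore open and has finite index $M$. So $g^M\in\mathcal G_0$ for all $g\in\mathcal G$.

**Step 2: if $g\in\mathcal G_0$, then $g_j(p)=1$ for all $p\nmid R$.** Let $u_j$ be the real completely additive function with $u_j(p)=\arg(g_j(p)p^{-i\tau_j})$. Apply Lemma 5.1(b) to $f_j=\tau_j\log+u_j$ with $t=1$.

This gives $\sum_j\tau_j=0$, and $g_j(p)=p^{i\tau_j}$ for $p\nmid R$. It also shows that $\prod_jL_j(n)^{i\tau_j}$ is constant. By $(\ast)$, every $\tau_j$ is zero.

**Step 3: every solution is given by Dirichlet characters.** Let $Q$ be a multiple of $R$. Consider the forms $L_j^Q(n)=L_j(Q^bn+1)$, with $b$ large. The part of $L_j^Q(n)$ composed of primes dividing $Q$ is independent of $n$, and so is the residue of its cofactor modulo $Q$. The analogue of $R$ for these forms has only prime factors dividing $Q$.

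For a completely multiplicative function $g$, let $g^{[Q]}$ be obtained by setting its values at the primes dividing $Q$ equal to $1$.

Let $g\in\mathcal G$. Then $(g_j^{[R]})_j$ is a solution for the forms $L_j^R$. By Steps 1 and 2, its values are $M$th roots of unity. So (T3) supplies Dirichlet characters $\chi_j$.

Take $Q$ divisible by $R$ and by the moduli of the $\chi_j$. Then $((g_j\overline{\chi_j})^{[Q]})_j$ is a solution for the forms $L_j^Q$, and it belongs to their group $\mathcal G_0$. Step 2, applied to these forms, gives
$$g_j(p)=\chi_j(p)\qquad(p\nmid Q).$$

**Step 4: the moduli.** Factor $\chi_j=\prod_{p\mid Q}\chi_{j,p}$ into characters of prime power modulus. Define a locally constant character $\psi_{j,p}$ of $\mathbb Q_p^\times$ to equal $\chi_{j,p}$ on the units, with
$$\psi_{j,p}(p)=g_j(p)\prod_{\ell\mid Q,\ \ell\ne p}\overline{\chi_{j,\ell}(p)}.$$
Then $g_j=\prod_{p\mid Q}\psi_{j,p}$ on $\mathbb N$. The function
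$$(z_p)_{p\mid Q}\longmapsto\prod_{p\mid Q}\prod_j\psi_{j,p}(L_j(z_p))\tag{12}$$
is locally constant on $\prod_{p\mid Q}\mathbb Z_p$ away from the roots of the forms. It is constant on the dense subset $\mathbb N$, so it is constant.

Suppose $p\nmid a_j$. Let $z_p$ vary near the root $-b_j/a_j\in\mathbb Z_p$, with the other coordinates fixed. Every factor of (12) other than $\psi_{j,p}(L_j(z_p))$ stays constant. So $\psi_{j,p}$ is constant on a punctured neighbourhood of $0$, and hence is trivial.

Thus, on the integers coprime to $a_j$, the function $g_j$ is a Dirichlet character modulo a power of $a_j$. For $g\in\mathcal G_0$ this character is principal, by Step 2. Since $\mathcal G_0$ has finite index, there is one exponent $e$ such that the modulus $a_j^e$ serves for every $g\in\mathcal G$ and every $j$.

**Step 5: duality.** A subgroup of a discrete abelian group is the intersection of the kernels of the characters that are trivial on it. Write $\Gamma_{n_0}$ for the group in the theorem.

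A character of $(\mathbb Q_{>0})^k$ that is trivial on $\Gamma_1$ belongs to $\mathcal G$. By Step 4, it is trivial on every integer tuple with $r_j\equiv1\pmod{a_j^e}$. So these tuples lie in $\Gamma_1$.

A character that is trivial on $\Gamma_{n_0}$ is a solution for the forms $L_j(n+n_0-1)$. The constancy of (12) for those forms shows that it is also trivial on the tuples with $1\le n<n_0$. Hence $\Gamma_{n_0}=\Gamma_1$.

Finally, the quotient is generated by taking, in each coordinate $j$, the primes dividing $a_j$ and one representative of each reduced class modulo $a_j^e$. ∎
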